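\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gd}{gd}

\begin{document}

\begin{center}
\textbf{\Large The least bending energy of a smoothly immersed hyperbolic disc}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.5cm}

\centerline{\bf Abstract}
We determine the exact asymptotics of the least bending energy $\int(k_1^2+k_2^2)\,dA$ among $C^2$ isometric immersions into $\R^3$ of a hyperbolic disc of large radius $R$: it is $(\frac\pi2+o(1))e^{2R}$. More generally, for $1<p<\infty$ the least value of $\int|\II|^p\,dA$ is asymptotic to $\frac{2\pi}{p-1}\cosh^pR$. All nearly optimal immersions share the curvature profile $\cosh R/\cosh\rho$, where $\rho$ is the distance to the centre. The proof consists of: $a)$ a sharp local form of Hilbert's theorem, which bounds the total curvature of a fixed ball from below in terms of its distance to the boundary; $b)$ a matching construction by slowly modulated solutions of the sine-Gordon equation.

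\section{Introduction}

By Hilbert's theorem \cite{Hil}, the hyperbolic plane has no regular isometric immersion into $\R^3$. Each of its discs does have one, so the obstruction must show up as a cost that grows with the radius. Two lines of research lead to the problem of computing this cost.

The first is geometric. In asymptotic coordinates, a surface of curvature $-1$ is described by a solution of the sine-Gordon equation, and the formula of Hazzidakis \cite{Haz} bounds the area of every coordinate rectangle by $2\pi$. This lies behind the proofs of Hilbert and Holmgren \cite{Hol}. Hartman and Wintner \cite{HW} extended the theory to surfaces of class $C^2$, and Efimov extended the non-existence theorem to variable curvature, see \cite{Mil}.

The second comes from the elasticity of thin sheets with a prescribed metric, such as leaves and swelling gels \cite{ESK}. In the limit of small thickness, such a sheet minimises the bending energy, essentially $\int|\II|^2dA$, among $W^{2,2}$ isometric immersions \cite{LP}. Gemmer and Venkataramani \cite{GV} studied this problem for hyperbolic discs. They examined smooth examples, among them Minding's hyperboloids of revolution, and found numerically that certain piecewise smooth surfaces do better. For general smooth immersions they considered the maximum of the principal curvatures in place of the energy. Shearman and Venkataramani \cite{SV} conjectured that the logarithm of the least possible maximum is of order $R$ in the class $C^2$, and of order $\sqrt R$ once branch points are allowed. The exponential growth of the maximum in the class $C^2$ was recently proved in \cite{Peak}, which is the closest earlier result.

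A bound on the maximum does not control the energy, because the equations are hyperbolic and curvature can concentrate on arbitrarily thin sets. As far as we know, even the exponential rate of the least energy of a smooth immersion has remained open. The area gives a lower bound of order $e^R$, while Minding's hyperboloids give an upper bound of order $Re^{2R}$. Theorem \ref{main} below determines both the rate and the constant.

The main difficulty is that the sine-Gordon equation has no preferred time direction here. Near the value $0$ its solutions grow exponentially along one principal direction, near the value $\pi$ they grow along the other, and a surface may switch between the two regimes arbitrarily often. We therefore work with areas of coordinate rectangles, which treat both directions alike, and only use the angle modulo $\pi$.

Section \ref{gen} collects the classical facts that we need. Section \ref{res} states the main result and reduces it to a local lower bound and a construction. These are established in Sections \ref{lower} and \ref{upper}. We end with some open questions.

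\section{Generalities}\label{gen}

\subsection{Notation}

Let $\HH\subset\R^{2,1}$ be the hyperboloid of curvature $-1$, let $\rho$ be the distance to a point $O$, and let $D_R=\{\rho<R\}$. The {\it depth} of a point of $D_R$ is $d=R-\rho$. In polar coordinates $(\rho,\varphi)$, and in Fermi coordinates $(s,\tau)$ along a geodesic $s=0$ through $O$, we have
\begin{equation}\label{fermi}
dA=\sinh\rho\,d\rho\,d\varphi=\cosh s\,ds\,d\tau\,,\qquad \cosh\rho=\cosh s\cosh\tau\,.
\end{equation}
A geodesic at distance $h$ from $O$ subtends there the angle $\pi-2\gd h$, where $\gd h=\int_0^hd\tau/\cosh\tau$.

The letter $C$ denotes varying positive constants. These constants, and all terms $o(1)$ as $R\to\infty$, are uniform over immersions but may depend on parameters declared to be fixed.

We use the Gronwall inequality in two variables. For bounded $f$ and constant $c$, iteration gives
\begin{equation}\label{volt}
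f(a,b)\le c+\int_0^a\!\!\int_0^bf\quad\Longrightarrow\quad f(a,b)\le c\,I_0(2\sqrt{ab})\,,
\end{equation}
and the same holds with both inequalities reversed. The Bessel function satisfies $e^x/(C\sqrt{1+x})\le I_0(x)\le e^x$.

\subsection{Elements of the theory of pseudospherical surfaces}

Consider a $C^2$ isometric immersion of $D_R$ into $\R^3$, with principal curvatures $k_1,k_2$, and put $|\II|=(k_1^2+k_2^2)^{1/2}$.

\begin{proposition}\label{class}
There are continuous unit vector fields $e_1,e_2$ on $D_R$, along the asymptotic directions, which are locally the coordinate fields of $C^1$ coordinates $(u,v)$. If $\omega\in(0,\pi)$ is the angle between them, the principal curvatures have moduli $\tan\frac\omega2$ and $\cot\frac\omega2$. On every coordinate rectangle,
\begin{equation}\label{haz}
\int_{u_1}^{u_2}\!\!\int_{v_1}^{v_2}\sin\omega=\omega(u_2,v_2)-\omega(u_2,v_1)-\omega(u_1,v_2)+\omega(u_1,v_1)\,.
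\end{equation}
The position vector $X\in\HH$ satisfies $X_{uv}=X\cos\omega$.
\end{proposition}

\begin{proof}
Everything except the last sentence is the classical description of such surfaces, valid in the class $C^2$ by \cite{HW}; see also \cite{Mil,SV}.

For smooth $\omega$, the metric $du^2+2\cos\omega\,du\,dv+dv^2$ has $\Gamma^k_{uv}=0$, so that $X_{uv}=\langle X_u,X_v\rangle X$. In general, smooth the values of $\omega$ on two sides of a small rectangle and solve $\omega_{uv}=\sin\omega$. The resulting smooth metrics have curvature $-1$ and converge uniformly to the given one. Their suitably normalised isometries into $\HH$ converge uniformly to $X$, and the integrated equation passes to the limit.
\end{proof}

We write $z+(a,b)$ for the point reached from $z$ by following $e_1$ for time $a$ and $e_2$ for time $b$. It is defined whenever $|a|+|b|<d(z)$. More generally, a coordinate rectangle can be enlarged as long as it stays away from $\partial D_R$. When the base point $z$ is clear, $\omega(a,b)$ means $\omega(z+(a,b))$.

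These translations preserve the measure $dm=du\,dv=dA/\sin\omega$. Since $|k_1|+|k_2|=2/\sin\omega$ and $\min|k_i|\le1$, we have
\begin{equation}\label{IIm}
|\II|\,dA\ge2\,dm-dA\,.
\end{equation}
We may exchange $e_1$ and $e_2$, or reverse either of them. A reversal changes $\omega$ into $\pi-\omega$ and preserves all the formulas above.

\section{The main result: exact asymptotics of the bending energy}\label{res}

\begin{definition}
$E_p(R)$ is the infimum of $\int_{D_R}|\II|^p\,dA$ over all $C^2$ isometric immersions of $D_R$ into $\R^3$.
\end{definition}

The main theorem rests on two propositions, proved in Sections \ref{lower} and \ref{upper}. The first shows that a distant boundary forces large curvature on every fixed ball about the centre.

\begin{proposition}\label{local}
Fix $r>0$. Every $C^2$ isometric immersion of $D_R$ satisfies
\begin{equation}\label{loc}
\frac1{\cosh R}\int_{D_r}|\II|\,dA\ \ge\ \int_{D_r}\frac{dA}{\cosh\rho}-o(1)\ =\ 2\pi\log\cosh r-o(1)\,.
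\end{equation}
\end{proposition}

\begin{proposition}\label{constr}
Fix $\delta\in(0,\frac14)$. For large $R$ there is a $C^\infty$ isometric immersion of $D_R$ such that, at every point,
\begin{equation}
|\II|\le\frac{1+o(1)}{1-2\delta}\,\frac{\cosh R}{\cosh\rho}+2R^3\,.
\end{equation}
\end{proposition}

\begin{theorem}\label{main}
Fix $1<p<\infty$. As $R\to\infty$,
\begin{equation}\label{asym}
E_p(R)=\Big(\frac{2\pi}{p-1}+o(1)\Big)\cosh^pR\,.
\end{equation}
In particular $E_2(R)\sim\frac\pi2e^{2R}$. For any family of $C^2$ isometric immersions whose energies obey \eqref{asym}, the functions $|\II|/\cosh R$, extended by zero, converge to $1/\cosh\rho$ in $L^p(\HH)$.
\end{theorem}

\begin{proof}
Put $f_R=|\II|/\cosh R$ and $g=1/\cosh\rho$, so that $\|g\|_p^p=2\pi/(p-1)$. The constant $2R^3$ has norm $O(R^3e^{R/p})=o(e^R)$ in $L^p(D_R)$. Hence Proposition \ref{constr} gives the upper bound, on letting $\delta\to0$.

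The function $g^{p-1}$ is a positive superposition of indicator functions of discs $D_r$. By \eqref{loc} and Fatou's lemma, every family of immersions satisfies
\[
\liminf\int g^{p-1}f_R\,dA\ge\|g\|_p^p\,.
\]
H\"older's inequality gives $\liminf\|f_R\|_p\ge\|g\|_p$, which is the lower bound. It also gives $\liminf\|f_R+g\|_p\ge2\|g\|_p$. If $\|f_R\|_p\to\|g\|_p$, uniform convexity then implies $f_R\to g$.
\end{proof}

Since \eqref{loc} is local, it also applies to arbitrary domains.

\begin{corollary}
For $1\le p<\infty$ there is $c_p>0$ such that every $C^2$ isometric immersion of an open set $\Omega\subsetneq\HH$ satisfies
\[
\int_\Omega|\II|^p\,dA\ge c_p\int_\Omega e^{p\dist(z,\partial\Omega)}\,dA(z)\,.
\]
\end{corollary}

\begin{proof}
If $\dist(z,\partial\Omega)$ exceeds a suitable constant, \eqref{loc} and Jensen's inequality bound $e^{p\dist(z,\partial\Omega)}$ by a constant times the integral of $|\II|^p$ over the unit ball about $z$. Integrate this over $z$. At the remaining points use $|\II|\ge\sqrt2$.
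\end{proof}

\section{The lower bound}\label{lower}

We show that the central part of the surface is almost ruled by geodesics. We then bound the density $\sin\omega=dA/dm$ on a distant annulus, and carry the measure $m$ back to the centre along the rulings. Throughout, $R$ is large and we use the scales
\[
w=R^{2/3}\,,\qquad t=R^{3/4}\,,\qquad n=t/100\,,\qquad \ell=R^{4/5}\,.
\]

\subsection{The area of a coordinate square}

\begin{proposition}\label{crude}
There are absolute constants $C,K$ such that, at every point of depth $d>2$,
\[
\int_{-1}^1\!\int_{-1}^1\sin\omega(a,b)\,da\,db\le Cd^Ke^{-d}\,.
\]
\end{proposition}

\begin{proof}
We may assume that $T=d/2$ is large. For $0\le a,b<T$ let $S(a,b)=\int_{-a}^a\int_{-b}^b\sin\omega$. By \eqref{haz}, $S$ is the alternating sum of the four angles $\omega(\pm a,\pm b)$. Since $|\sin|$ is subadditive,
\[
0\le S<2\pi\,,\qquad 0\le S_a,S_b\le4T\,,\qquad S_{ab}=\sum\sin\omega(\pm a,\pm b)\ge|\sin S|\,.
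\]
Where $k\pi<S<(k+1)\pi$, the function $W=\tan\frac{S-k\pi}2$ is increasing in each variable. It satisfies $W_{ab}\ge W$, because the tangent is convex and $S_aS_b\ge0$. Write $S(x)$ and $W(x)$ for the values at $(x,x)$. By \eqref{volt},
\begin{equation}\label{grow}
W(x_2)\ge W(x_1)\,I_0\big(2(x_2-x_1)\big)
\end{equation}
whenever $x_1\le x_2$ and $S(x_1),S(x_2)$ lie in the same interval $(k\pi,(k+1)\pi)$.

Wherever $S\ge1$ we also have
\[
S_b=\int_0^aS_{ab}\,da'\ge\frac1{4T}\int_0^a|\sin S|\,S_a\,da'\ge\frac1{10T}\,.
\]
Suppose that $S(x)$ stays in $(1,\pi)$, or in $(\pi,2\pi)$, on an interval $(x_1,x_2)$ of length greater than $2$. Then $W(x_1+1)\ge1/(20T)$ and $W(x_2-1)\le20T$, so \eqref{grow} gives $x_2-x_1\le C\log T$. Consequently $S(T-C\log T)\le1$. Now apply \eqref{grow} between $1$ and $T-C\log T$.
\end{proof}

\subsection{An approximate ruling by geodesics}

\begin{proposition}\label{ruled}
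Let $\rho(z)\le\ell$ and $Q=[-\ell,\ell]^2$. There are a unit speed geodesic $\gamma$ and $1$-Lipschitz functions $U,V$, vanishing at $0$, such that
\begin{equation}\label{UV}
\sup_Q\,\dist\big(z+(a,b),\gamma(U(a)+V(b))\big)+\iint_Q|\cos\omega-U'V'|\le e^{-R/2}\,.
\end{equation}
At least one of $U,V$ is $\pm\mathrm{id}$.
\end{proposition}

\begin{proof}
Call a quantity {\it small} if it is at most $e^{C\ell-R}$. On $Q$, the vector $X$ and all unit tangent vectors have Euclidean norm at most $e^{C\ell}$.

By Proposition \ref{crude}, $\iint_Q\sin\omega$ is small. Choose $(a_0,b_0)\in[0,1]^2$ such that $\sin\omega(a_0,b_0)$ and the integrals of $\sin\omega_1$ and $\sin\omega_2$ over $[-\ell,\ell]$ are small, where $\omega_1=\omega(\cdot,b_0)$ and $\omega_2=\omega(a_0,\cdot)$. Reversing $e_1$ if necessary, we may assume that $\omega(a_0,b_0)$ is small. By \eqref{haz},
\begin{equation}\label{split}
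\omega(a,b)-\omega_1(a)-\omega_2(b)\quad\text{is small on }Q\,.
\end{equation}
Put $U=\int_{a_0}^a\cos\omega_1$ and $V=\int_{b_0}^b\cos\omega_2$. Then $\cos\omega-U'V'$ is small in $L^1(Q)$.

Let $\gamma$ be the geodesic with initial data $(X,X_b)$ at $(a_0,b_0)$. On the line $b=b_0$ we have $(X_b)_a=X\cos\omega_1$, and $X_a-X_b\cos\omega_1$ is small in $L^1$. Since $\gamma''=\gamma$, Gronwall's inequality shows that $X-\gamma(U)$ is small on this line. In the same way $X-\gamma(V)$ is small on the line $a=a_0$.

Now $Y=\gamma(U+V)$ solves $Y_{ab}=U'V'Y$, while $X_{ab}=X\cos\omega$. By \eqref{volt}, $X-Y$ is small on $Q$.

Finally, \eqref{split} and $\omega<\pi$ imply that one of the $\omega_i$ is everywhere at most $2\pi/3$. For that one, $1-\cos\omega_i\le\sqrt3\sin\omega_i$, so we can replace $\cos\omega_i$ by $1$ with a small error. A shift of the parameter of $\gamma$ makes $U(0)=V(0)=0$.
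\end{proof}

The other family of asymptotic lines may run back and forth along $\gamma$, and which family is straight can depend on $z$. We interpolate between the two as follows.

\begin{definition}
A point $z$ is {\bf $u$-straight} if $\dist(z+(-2t,0),z+(2t,0))\ge4t-e^{-R/3}$, and {\bf $v$-straight} if the same holds in the second variable. For $\rho(z)\le\ell$, let $\lambda(z)$ be the supremum of the numbers $\theta\in[0,1]$ such that $z+(a,b)$ is $u$-straight whenever $|a|,|b|<\theta\ell/2$.
\end{definition}

The function $\lambda$ changes by at most $2\max(|a|,|b|)/\ell$ under translation by $(a,b)$. If $\lambda(z)>0$, then $z$ is $u$-straight, so $U(a)=\sigma a+O(e^{-R/3})$ for $|a|\le2t$, with $\sigma=\pm1$. If $\lambda(z)<1$, then $U\ne\pm\mathrm{id}$ by \eqref{UV}. In that case $V(b)=\sigma'b$ with $\sigma'=\pm1$, and $z$ is $v$-straight. Hence, for $|s|\le2t$, the point
\[
\Phi(z,s)=z+\big(\lambda\sigma s,(1-\lambda)\sigma's\big)
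\]
lies within $O(e^{-R/3})$ of $\gamma(s)$.

Where $0<\lambda<1$, the product $\sigma\sigma'$ is locally constant, since it records whether $\dist(z,z+(1,1))$ is near $2$ or near $0$. The disc is simply connected, so the overall sign can be chosen to make $\Phi$ continuous.

Let $g_z$ be the oriented unit speed geodesic from $z=g_z(0)$ through $\Phi(z,1)$, and let $h(z)$ be its signed distance from $O$. Both are continuous in $z$. For $\rho(z)\le2t$ they have the following properties.
\begin{itemize}
\item[(G1)] For $|s|\le2t$, the point $\Phi(z,s)$ is within $e^{-R/4}$ of $g_z(s)$.
\item[(G2)] If $z'=z+(a,b)$ with $|a|,|b|\le2t$, the oriented geodesics $g_{z'}$ and $g_z$ are $e^{-R/4}$-close in $D_{10t}$. In particular $h(z')=h(z)+o(1)$.
\end{itemize}
Indeed, in each case the geodesic passes within $O(e^{-R/3})$ of two points of $\gamma$ at distance $1+o(1)$, and this error grows by at most $e^{Ct}$. The orientations in (G2) agree by continuity in $(a,b)$.

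We now count the rulings that pass near the centre, using the annulus $\cL=\{t\le\rho\le t+1\}$.

\begin{proposition}\label{cover}
Fix $\eta>0$. There is a set of angles $\varphi$, of measure at least $4\gd\eta-o(1)$, over which all points of $\cL$ satisfy $|h|\le\eta$.
\end{proposition}

\begin{proof}
Fix $0<\eta'<\eta$. The unit field $g_z'(0)$ is continuous on the disc, so it has winding number zero on the circle $\rho=t/2$. Its angle with the radial direction therefore takes every value on that circle, and $h$ takes both values $\pm t/2$. Choose an arc $J$ of the circle on which $h$ runs from $-\eta'$ to $\eta'$ and $|h|\le\eta'$.

Let $\varphi_\pm(z)$ be continuous determinations on $J$ of the polar angles of $g_z(\pm\infty)$. Their difference changes by $4\gd\eta'$ along $J$, so their increments satisfy
\[
|\Delta\varphi_+|+|\Delta\varphi_-|\ge4\gd\eta'\,.
\]
Let $g_z(s_0(z))$ be the point of $g_z$ nearest to $O$. Consider the two maps $\Phi(z,s_0(z)\pm s)$ on $J\times[t-\eta-1,t+2]$. By (G1), $\rho<t$ on one side of this rectangle and $\rho>t+1$ on the opposite side, and the polar angle is $\varphi_\pm(z)+o(1)$ throughout. By the Poincar\'e--Miranda theorem, the image contains the part of $\cL$ over an interval of angles of length $|\Delta\varphi_\pm|-o(1)$.

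By (G2), $|h|\le\eta$ on both images. They are disjoint, because the rulings point outwards on one and inwards on the other. Since $4\gd\eta<2\pi$, the claim follows on letting $\eta'\to\eta$.
\end{proof}

\subsection{The sharp bound on the area density}

The next proposition removes the polynomial loss in Proposition \ref{crude}. The constant $2$ comes from the pseudosphere, which appears as a limit near the boundary.

\begin{proposition}\label{kink}
Fix $\delta\in(0,1)$, and take a base point of depth $d_0\ge R/2$. The mean value of $\sin\omega$ over the set $\{|a+b-n|\le\delta,\ |a-b|\le w\}$ is at most $(2+o(1))e^{n+\delta-d_0}$.
\end{proposition}

\begin{proof}
Moving the base point by at most $1/R$ in each coordinate changes $d_0,\delta,w$ by $o(1)$. By Proposition \ref{crude} and averaging over such moves, we may assume that
\begin{equation}\label{axes}
\sin\omega(0,0)+\int_0^{2d_0/3}e^{-s}\big(\sin\omega(s,0)+\sin\omega(0,s)\big)\,ds\le R^Ce^{-d_0}\,.
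\end{equation}
Let $B(a,b)=\int_0^a\int_0^b\sin\omega$ for $a,b\ge0$. Summing Proposition \ref{crude} over unit squares, and using $B<2\pi$, we get
\begin{equation}\label{Bbound}
B\le C(1+d_0-a-b)^Ke^{a+b-d_0}\qquad\text{for }a+b<d_0\,.
\end{equation}
By \eqref{haz},
\begin{equation}\label{BE}
\omega=B+\omega(a,0)+\omega(0,b)-\omega(0,0)\,,\qquad\big|\sin\omega-|\sin B|\big|\le E\,,
\end{equation}
where $E=\sin\omega(a,0)+\sin\omega(0,b)+\sin\omega(0,0)$. By \eqref{axes}, $E\to0$ in $L^1([0,2d_0/3]^2)$.

We first prove that, for each fixed $r>0$,
\begin{equation}\label{top}
B\le(2+o(1))e^{-r}\qquad\text{on }\{a+b=d_0-r,\ |a-b|\le2w\}\,.
\end{equation}

{\it Step 1: a limit near the boundary.} Take any sequence of immersions with $R\to\infty$, and of points as in \eqref{top}. In Steps 1--3 we translate the coordinates so that the chosen point is $(-r/2,-r/2)$, and we put $x=a+b$. Thus $d\ge-x$.

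The functions $B$ are bounded and monotone in each variable, so a subsequence converges locally in $L^1$ on $\{x<0\}$. By \eqref{Bbound} and \eqref{BE}, the convergence is locally uniform and the limit satisfies
\[
B_\infty=\cI|\sin B_\infty|\,,\qquad 0\le B_\infty\le C(1+|x|)^Ke^x\,,\qquad\text{where }\ \cI f=\int_{-\infty}^a\int_{-\infty}^bf\,.
\]

{\it Step 2: identification of the limit.} Since $\cI e^{2x}=\frac14e^{2x}$, the operator $\cI$ is a contraction on functions that are $O(e^{2x})$. As $|\sin B_\infty|-B_\infty$ is such a function, we can write $B_\infty=H+O(e^{2x})$ with $H=\cI H$.

We use a Liouville argument of Choquet--Deny type \cite{CD}. The function $G=e^{-x}H$ is $O((1+|x|)^K)$ and satisfies
\[
G(a,b)=\int_0^\infty\!\!\int_0^\infty e^{-a'-b'}G(a-a',b-b')\,da'\,db'\,.
\]
In other words, it is harmonic for a random walk with exponentially distributed steps. Extend $G$ to $x\ge0$ as its expected value at the first entrance of this walk into $\{x<0\}$. The extension is bounded on $x\ge0$, because the overshoot has exponential tails, and the equation now holds on $\R^2$.

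The Fourier transform of $G$ is therefore supported where $(1+i\xi)(1+i\zeta)=1$, that is, at the origin. So $G$ is a polynomial. It is bounded on each line $x=\mathrm{const}$, hence depends on $x$ alone, and the equation forces it to be a constant $\alpha\ge0$.

If $\alpha=0$, then $B_\infty=0$ by the contraction property. Otherwise put $x_*=\log(4/\alpha)$, and let $\Theta(x)$ be the solution of $\Theta''=|\sin\Theta|$ that equals $4\arctan e^{x-x_*}$ for $x\le x_*$. It exceeds $\pi$ for $x>x_*$. We have $\Theta=\cI|\sin\Theta|$ and $B_\infty-\Theta=O(e^{2x})$, so the contraction property gives $B_\infty=\Theta$.

{\it Step 3: the inequality $\alpha\le2$.} Suppose that $\alpha>2$. Let $\theta_R$ be the supremum of those $\theta\le x_*/2+1$ for which the rectangle from the base point to $(\theta,\theta)$ lies in $D_R$. We may assume that $\theta_R\to\theta_\infty$. The same compactness and uniqueness arguments give $B\to\Theta$ on the quadrant $a,b<\theta_\infty$.

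By \eqref{BE}, $\omega-B$ approaches $\pi\mathbb Z$ in measure. Since $0<\omega<\pi$, it tends to $0$ locally in measure wherever $0<\Theta<\pi$. But $\omega-B$ is a function of $a$ plus a function of $b$. Its value at $(a,b)$ is thus a signed sum of its values at $(a,b')$, $(a',b)$ and $(a',b')$, where $a',b'$ can be taken very negative. Hence $\omega\to\Theta$ locally in measure on the whole quadrant.

In particular $\Theta\le\pi$ there, so $2\theta_\infty\le x_*$. For large $R$, the rectangle with corner $(\theta_R,\theta_R)$ must therefore reach $\partial D_R$.

On the other hand, the lines $a-b=\mathrm{const}$ have length element $\cos\frac\omega2\,dx$, and $\cos\frac\Theta2=\tanh(x_*-x)$. Fix a large $N$. We have $d\ge N$ for $x\le-N$. Integrating along these lines, and using that $d$ is Lipschitz in $(a,b)$, we find on the rest of the rectangle that
\[
d\ge N-\log\cosh(x_*+N)-o(1)\,.
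\]
As $N\to\infty$, the quantity $N-\log\cosh(x_*+N)$ tends to $\log(\alpha/2)>0$. So the rectangle stays away from $\partial D_R$, which is a contradiction.

Thus $\alpha\le2$, and $B_\infty\le2e^{-r}$ at the chosen point. This proves \eqref{top}.

{\it Step 4: averaging.} We return to the original coordinates and put $x=a+b$, $y=a-b$. Let $\chi(y)$ equal $1$ for $|y|\le w$ and then decrease to $0$ along a quarter period of a cosine, over a length $R^{3/5}$. Then $\int\chi=(2+o(1))w$, and $\chi''\ge-CR^{-6/5}\chi$ as a distribution.

By \eqref{BE}, $B_{xx}-B_{yy}=\sin\omega\ge B-B^3-E$. On the interval $[x_1,x_2]=[n/2,d_0-r]$, the function $M(x)=\int\chi B\,dy$ therefore satisfies
\[
M''\ge k^2M-f\,,\qquad k^2=1-CR^{-6/5}\,,\qquad f=\int\chi\,(B^3+E)\,dy\,.
\]
On the support of $\chi$ we have $a,b\le x/2+w$. By \eqref{axes} and \eqref{Bbound},
\[
\int_{x_1}^{x_2}e^{d_0-x}f\,dx\le(\varepsilon_r+o(1))\,w\,,
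\]
where $\varepsilon_r\to0$ as $r\to\infty$. The maximum principle gives
\[
M(x)\le M(x_1)+M(x_2)e^{-k(x_2-x)}+\frac1{2k}\int_{x_1}^{x_2}e^{-k|x-x'|}f(x')\,dx'\,.
\]
Take $|x-n|\le\delta$. The first term is negligible by \eqref{Bbound}, and $(1-k)R\to0$. Using \eqref{top}, we obtain
\[
M(x)\le(2+C\varepsilon_r+o(1))\,e^{x-d_0}\cdot2w\,.
\]
Since $\sin\omega\le B+E$ and $r$ is arbitrary, the proposition follows.
\end{proof}

Proposition \ref{kink} is sharp at points from which both asymptotic lines lead straight inwards. We now show that the other points carry negligible area.

\begin{definition}
A point $z$ is {\bf regular} if the distances from $z+(-n,0)$ to $z+(n,0)$, and from $z+(0,-n)$ to $z+(0,n)$, are both at least $2n-3/t$.
\end{definition}

\begin{proposition}\label{wall}
Fix $\eta>0$. If $z\in\cL$ is not regular and $|h(z)|\le\eta$, then
\[
\int_{-1}^1\!\int_{-1}^1\sin\omega(a,b)\,da\,db\le e^{-d(z)-t/2}\,.
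\]
\end{proposition}

\begin{proof}
After exchanging or reversing the fields, we may assume in Proposition \ref{ruled} that $U=\mathrm{id}$ and that $\gamma$ points outwards at $z$. Then $d(z+(a,b))\ge d(z)+|a|-|b|-C$ for $-t\le a\le0$.

By Proposition \ref{crude} and \eqref{UV}, there is $a_0\in[-t,-t+1]$ such that $\theta(b)=\omega(a_0,b)$ satisfies
\[
\int_{-n}^n\sin\theta\le\varepsilon:=R^Ce^{n-t-d(z)}\,,\qquad\int_{-n}^n|\cos\theta-V'|\le3e^{-R/2}\,.
\]
Outside a set of measure at most $1/t$, the angle $\theta$ is within $2t\varepsilon$ of $0$ or of $\pi$. If only one of these alternatives occurred, $z$ would be regular. So there is an interval $J\subset[-n,n]$ of length at most $1/t$ whose endpoints $b_0,b_1$ satisfy $\theta(b_0)\le2t\varepsilon$ and $\theta(b_1)\ge\pi-2t\varepsilon$.

Put $Y(a,b)=\omega(a,b)-\theta(b)$ for $a_0\le a\le1$. By \eqref{haz},
\begin{equation}\label{Y}
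Y(a,b')-Y(a,b)=\int_{a_0}^a\!\int_b^{b'}\sin\omega\,,\qquad\sin\omega\le|Y|+\sin\theta\,.
\end{equation}
Since $0<\omega<\pi$, we have $Y(a,b_0)\ge-2t\varepsilon$ and $Y(a,b_1)\le2t\varepsilon$. For each $a$, it follows that $|Y(a,\cdot)|\le2t\varepsilon$ somewhere on $J$. Hence $N(a)=\max_J|Y(a,\cdot)|$ satisfies
\[
N(a)\le Ct\varepsilon+\frac1t\int_{a_0}^aN\,,
\]
and so $N\le Ct\varepsilon$.

Now apply \eqref{volt} to \eqref{Y} on each side of the line $b=b_0$. For $|b|\le n$ this gives
\[
|Y|\le Ct\varepsilon\exp\big(2\sqrt{2n(t+1)}\big)\le Ct\varepsilon\, e^{0.3t}\,.
\]
The claim follows from the inequality in \eqref{Y}.
\end{proof}

\subsection{Proof of the local estimate}

Let $\cL_\eta=\{z\in\cL:|h(z)|\le\eta\}$.

\begin{proposition}\label{flux}
For each fixed $\eta>0$ we have $m(\cL_\eta)\ge(\gd\eta-o(1))\,e^R$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$, and let $G$ be the part of $\cL_{\eta-\delta}$ where $t+3\delta\le\rho\le t+1-3\delta$. On $\cL$ we have $e^ddA=(\frac12+o(1))e^R\,d\rho\,d\varphi$. Proposition \ref{cover} therefore gives
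\begin{equation}\label{Glow}
\int_Ge^d\sin\omega\,dm\ge\big(2(1-6\delta)\gd(\eta-\delta)-o(1)\big)e^R\,.
\end{equation}
We bound the left side from above by averaging over translations. If $Z\subset G$ and $P\subset[-w,w]^2$ is symmetric about the origin, the invariance of $m$ gives
\begin{equation}\label{fub}
\int_Ze^d\sin\omega\,dm=\int_{Z+P}\frac1{|P|}\int_P\big(1_Ze^d\sin\omega\big)(z'+q)\,dq\,dm(z')\,.
\end{equation}

First let $Z$ be the set of non-regular points of $G$, and let $P=[-\delta,\delta]^2$. Then $Z+P\subset\cL_\eta$ by (G2). By Proposition \ref{wall}, the contribution of $Z$ is $o(1)\,m(\cL_\eta)$.

At a regular point $z\in G$, \eqref{UV} provides signs $\sigma,\sigma'$ such that
\begin{equation}\label{lin}
d(z+(a,b))=d(z)-\sigma a-\sigma'b+o(1)\qquad\text{for }|a|,|b|\le n\,.
\end{equation}
Let $Z_\pm$ be the set of regular points of $G$ with $\sigma\sigma'=\pm1$, and put
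\[
P_\pm=\{|a\pm b|\le\delta,\ |a\mp b|\le w\}\,.
\]
By \eqref{lin} and (G2), the two sets $Z_\pm+P_\pm$ lie in $\cL_\eta$. They are disjoint, since translation by $(1,1)$ changes $d$ by nearly $\pm2$ on the first and by $o(1)$ on the second.

For $z'\in z+P_\pm$ with $z\in Z_\pm$, apply Proposition \ref{kink} with the fields $\sigma e_1,\sigma'e_2$ at the base point $z'-\frac n2(\sigma,\sigma')$. By \eqref{lin}, this point has depth $d(z')+n+o(1)$. So the inner mean in \eqref{fub} is at most $(2+o(1))e^{2\delta}$.

Adding the three contributions, the left side of \eqref{Glow} is at most $(2e^{2\delta}+o(1))\,m(\cL_\eta)$. Let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Fix $0<r'<r$. Let $\kappa(\eta)$ be the length of the intersection of $D_{r'}$ with a geodesic at distance $|\eta|$ from $O$.

Suppose that $\lambda(z)>0$. Then the arc $z+(a,0)$, $|a|\le2t$, follows $g_z$ at unit speed in one of its two directions, up to an error $o(1)$. If $z\in\cL$, this arc spends time at least $\kappa(h(z))$ in $D_r$. If $z\in D_r$, it spends time at most $2+o(1)$ in $\cL$. Along the arc, $\lambda$ differs from $\lambda(z)$ by at most $\varepsilon=4t/\ell=o(1)$. By the invariance of $m$,
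\begin{align*}
\int_\cL(\lambda-\varepsilon)_+\,\kappa(h)\,dm&\le\int_{-2t}^{2t}\int_\cL(\lambda1_{D_r})(z+(a,0))\,dm(z)\,da\\
&\le(2+o(1))\int_{D_r}\lambda\,dm\,.
\end{align*}
The same holds for the second family of asymptotic lines, with $1-\lambda$ in place of $\lambda$. Adding the two inequalities gives
\[
2m(D_r)\ge(1-o(1))\int_\cL\kappa(h)\,dm=(1-o(1))\int_0^{r'}m(\cL_\eta)\,|\kappa'(\eta)|\,d\eta\,.
\]
By Proposition \ref{flux}, Fatou's lemma, integration by parts and \eqref{fermi},
\[
\liminf\frac{2m(D_r)}{\cosh R}\ge2\int_0^{r'}\frac{\kappa(\eta)}{\cosh\eta}\,d\eta=\int_{D_{r'}}\frac{dA}{\cosh\rho}\,.
\]
Let $r'\to r$ and use \eqref{IIm}.
\end{proof}

\section{The upper bound: a modulated hyperboloid}\label{upper}

Let $\phi(x,y)\in(0,\frac\pi2)$ be a smooth solution, on a simply connected domain, of
\begin{equation}\label{sg}
\phi_{xx}-\phi_{yy}=\sin\phi\cos\phi\,.
\end{equation}
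The metric $\cos^2\phi\,dx^2+\sin^2\phi\,dy^2$ then has curvature $-1$. Together with the form $\sin\phi\cos\phi\,(dx^2-dy^2)$ it satisfies the Gauss--Codazzi equations, so it defines an immersed surface with $|\II|\le\cot\phi+\tan\phi$.

Minding's hyperboloids, used in \cite{GV}, are the solutions $\phi=\psi_c(x)$ given by
\begin{equation}\label{minding}
\sin\psi_c=c\cosh s_c\,,\qquad s_c'=\cos\psi_c\,,\qquad s_c(0)=0\,.
\end{equation}
Their meridians become shorter as $c$ increases. We let $c$ vary so that each meridian is only as long as the disc requires.

\begin{proof}[Proof of Proposition \ref{constr}]
Define $c(\tau)$ and the coordinate $y$ by
\[
\frac1{c(\tau)}=\frac{\cosh R}{(1-2\delta)\cosh\tau}+R^3\,,\qquad y=\int_0^\tau\frac{d\tau'}{c(\tau')}\,.
\]
Then $|\partial_y\log c|\le c\le R^{-3}$. Let $\phi$ be the global smooth solution of \eqref{sg} with $\phi=\arcsin c$ and $\phi_x=0$ at $x=0$.

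Fix $y$, with its value of $c$, and define $x_*(y)>0$ by $\sin\psi_c(x_*)=1-\delta$. For $0\le x\le x_*$, \eqref{minding} gives
\[
0\le x-s_c(x)\le C\int_0^{s_c(x)}c^2\cosh^2s\,ds\le C\,.
\]
Hence $c\cosh x\le C\sin\psi_c$ and $x_*\le R+C$.

On the interval of dependence of $(x_*,y)$, the initial values of $\phi-\psi_c$ and of $\phi_y$ are $O(Rc^2)$ and $O(c^2)$ respectively. Both functions solve equations of the form $f_{xx}-f_{yy}=qf$, with $|q|\le1$ and $f_x(0,\cdot)=0$. By d'Alembert's formula and iteration, such a solution grows by a factor of at most $\cosh x$. For $|x|\le x_*$ we obtain
\begin{equation}\label{close}
|\phi(x,y)-\psi_c(x)|\le CRc^2\cosh x\le CRc\sin\psi_c\,,\qquad|\phi_y(x,y)|\le Cc^2\cosh x\,.
\end{equation}
In particular $0<\phi<\frac\pi2$ and $\tan\phi\le C$ on $\Omega=\{|x|\le x_*(y)\}$.

The line $x=0$ is a geodesic with arclength $\tau$. Let $X:\Omega\to\HH$ be the local isometry that maps it to the axis of the Fermi coordinates, with $x>0$ on the side $s>0$.

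The curves $y=\mathrm{const}$ have geodesic curvature $\pm\phi_y/\cos\phi$. The angle $\vartheta$ between their images and $\partial_s$ therefore satisfies
\[
\vartheta_x=\pm\phi_y-\cos\phi\tanh s\sin\vartheta\,,\qquad\vartheta(0,y)=0\,.
\]
The last term decreases $|\vartheta|$ as $|x|$ grows, so $|\vartheta|\le Cc$ by \eqref{close}. Integrating $s_x=\cos\phi\cos\vartheta$ and $\tau_x=\cos\phi\sin\vartheta/\cosh s$, we find that $X(x,y)$ has Fermi coordinates $(s_c(x),\tau(y))+o(1)$, uniformly on $\Omega$.

It follows that $X$ is proper. Moreover, by \eqref{fermi}, on the image of $\partial\Omega$ we have
\[
\cosh\rho\ge(1-o(1))\,\frac{1-\delta}{1-2\delta}\,\cosh R>\cosh R\,.
\]
The component of $X^{-1}(D_R)$ containing the origin is therefore a covering space of $D_R$, and so is isometric to it. This gives a smooth isometric immersion of $D_R$.

At the point with Fermi coordinates $(s,\tau)$, \eqref{close} gives $\sin\phi=(1+o(1))\,c(\tau)\cosh s$. Hence
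\[
|\II|\le\frac1{\sin\phi}+C\le\frac{1+o(1)}{1-2\delta}\,\frac{\cosh R}{\cosh\rho}+2R^3\,.\qedhere
\]
\end{proof}

\section*{Conclusions}

Theorem \ref{main} shows that the least bending energy of a smooth hyperbolic disc is asymptotically the square of its area divided by $2\pi$. For nearly optimal surfaces this energy is concentrated at bounded distance from the centre, although the constraint responsible for it acts at the rim.

Several questions remain. Our lower bound uses asymptotic coordinates, so it does not apply to the branched $C^{1,1}$ surfaces of \cite{GV,SV}. We have not determined the infimum over $W^{2,2}$ isometric immersions. The compactness argument in Proposition \ref{kink} gives no rate, and the next term in \eqref{asym} is unknown to us. Finally, it would be interesting to know whether a local bound such as \eqref{loc} survives for variable curvature, in the setting of Efimov's theorem.

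\end{document}
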